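\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IS}{\mathbb S}

\title{Zoll metrics on projective spaces\\ depend on finitely many parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spheres carry families of Zoll metrics that depend on arbitrary functions. On projective spaces the symmetric metrics are conjectured to be the only Zoll metrics. We prove that, among simply connected manifolds, functional parameters occur only on homotopy spheres. Near an arbitrary Zoll metric on any other simply connected manifold, the Zoll metrics are parametrized, up to isometry, by a compact subset of a finite dimensional vector space. No assumption is made on curvature, symmetry or conjugate points. The main step uses the reversal of geodesics and a Stiefel--Whitney class of the negative bundle to produce Jacobi fields without interior zeros. These make the linearized Zoll condition elliptic.
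\end{abstract}

\tableofcontents

\section*{Introduction}

A closed Riemannian manifold is a \emph{Zoll manifold} if its unit speed geodesics are all periodic and have the same least period. We do not require the geodesics to be simple, and throughout we scale Zoll metrics so that this period is $1$. Berger conjectured that on a simply connected manifold periodicity alone implies the Zoll property. For spheres this is a theorem of Gromoll and Grove \cite{GG} in dimension two, of Radeschi and Wilking \cite{RW} in dimension at least four, and of Dittmer \cite{Di} in dimension three.

Behind Berger's conjecture stands the problem of finding all Zoll metrics. On every sphere of dimension at least two, constructions of Zoll and Weinstein give Zoll metrics depending on an arbitrary function \cite[Chapter 4]{Be}. On $\IS^2$ there are many more \cite{Gu}. On projective spaces the symmetric metrics are expected to be the only ones, see for instance \cite{AG}. This is known for real projective spaces \cite[Appendix D]{Be}.

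For $\IC P^n$ and $\mathbb HP^n$ with $n\geq2$, and for the Cayley plane, Tsukamoto \cite{Ts} proved that the symmetric metric is infinitesimally rigid, and Kiyohara \cite{Ki} proved that it is locally rigid. The global results require additional structure. The recent preprint \cite{OAI} on the Blaschke conjecture assumes that the injectivity radius equals the diameter, and \cite{LS} assumes an entire Grauert tube. These results do not apply to a general Zoll metric far from the symmetric one. In particular, they leave open whether such metrics can depend on arbitrary functions, as they do on spheres. We show that they cannot.

Let $\delta$ be the divergence of a Zoll metric $g$. For a symmetric $2$-tensor $h$ and $v\in T^1M$, put
\[
I_gh(v)=\int_0^1h(\dot\gamma_v,\dot\gamma_v)\,dt,
\qquad
\mathcal K_g=\{h\in L^2:\ \delta h=0,\ I_gh=0\}.
\]
The smooth elements of $\mathcal K_g$ represent the infinitesimal Zoll deformations of $g$ modulo Lie derivatives.

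\begin{theoremx}\label{thmA}
Let $(M,g)$ be a simply connected Zoll manifold which is not a homotopy sphere. Then there are an integer $\ell$, a compact subset $Z\ni0$ of the finite dimensional space $\mathcal K_g$, and Zoll metrics $g_z$, $z\in Z$, with $g_0=g$, such that:
\begin{enumerate}
\item[(i)] The map $z\mapsto g_z$ is continuous in the $C^\infty$-topology and bi-Lipschitz for the $L^2$-norm.
\item[(ii)] Every Zoll metric that is sufficiently $C^\ell$-close to $g$ is isometric to some $g_z$.
\end{enumerate}
In particular, the space of isometry classes of Zoll metrics on $M$ is locally compact.
\end{theoremx}

The underlying linear statement is the following.

\begin{theoremx}\label{thmB}
Let $(M,g)$ be a simply connected Zoll manifold which is not a homotopy sphere. Then $\mathcal K_g$ is finite dimensional and consists of smooth tensors.
\end{theoremx}

Both conclusions fail for every round sphere of dimension at least two. Neither theorem assumes that $M$ is homeomorphic to a projective space. We do not prove the rigidity conjecture itself: we neither show that $\mathcal K_g$ always vanishes nor exclude isolated non-symmetric Zoll metrics. Theorem~\ref{thmA} does show that every such Zoll metric with $\mathcal K_g=0$ is isolated. Together with \cite{Ts}, this contains Kiyohara's theorem.

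\medskip
The proof proceeds as follows. A singularity of $h$ at a covector $\xi$ is seen by the geodesics orthogonal to $\xi$. Along such a geodesic it can cancel against another singularity only if the Jacobi field with $Y(0)=0$ and $Y'(0)=\xi$ vanishes somewhere in $(0,1)$. This principle is due to Stefanov and Uhlmann \cite{SU1,SU2}, see also \cite{MSU}. In \cite{SU1} ellipticity is deduced from the assumption that enough geodesics have no conjugate points. Here every geodesic has conjugate points, and nothing is known about their position.

We control them by topology. Under reversal of geodesics, the negative bundle of the energy functional descends to the projective space $P(T_xM)$. A computation with Steenrod squares determines its top Stiefel--Whitney class. If cancellation were possible along all geodesics orthogonal to $\xi$, broken Jacobi fields would give a nowhere vanishing section over the hyperplane $P(\xi^\perp)$. The Stiefel--Whitney class rules this out unless $M$ is a homotopy sphere.

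We then construct a parametrix for $I_g$, with tame estimates that are uniform for all nearby metrics. This proves Theorem~\ref{thmB}. For Theorem~\ref{thmA} we compare a nearby Zoll metric with its smoothings, in the manner of Nash and Moser. The error in this comparison is quadratic, and this bounds all derivatives in terms of finitely many.

\section{Preliminaries}

From now on $(M,g)$ is as in Theorem~\ref{thmA} and $d=\dim M$. All metrics are smooth. The unit tangent bundle $T^1M$, the divergence and all norms refer to $g$.

\subsection{Geodesic flow}

By theorems of Bott, Samelson and McCleary (see the introduction of \cite{RW}),
\[
H^*(M;\IZ)\cong\IZ[y]/(y^{n+1}),\qquad \deg y=a\geq2,\qquad d=an .
\]
Thus $M$ is $(a-1)$-connected. Since $M$ is not a homotopy sphere, $n\geq2$, and so
\begin{equation}\label{eq:dim}
d\geq a+2 .
\end{equation}
Homology and cohomology will have coefficients in $\IZ/2\IZ$.

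The time one map of the geodesic flow is the identity, so every normal Jacobi field is $1$-periodic. For two Jacobi fields $J,Y$, the Wronskian $\langle J,Y'\rangle-\langle J',Y\rangle$ is constant.

\subsection{Free loop space and the energy functional}

Let $\Lambda M=W^{1,2}(\IR/\IZ,M)$ and $E(c)=\int_0^1|\dot c|^2dt$. We identify $M$ with the constant loops. The functional $E$ satisfies the Palais--Smale condition and is Morse--Bott \cite{Kl,RW}. Its positive critical values are the squares $j^2$, and each corresponding critical manifold is a copy of $T^1M$. Let $K$ be the critical manifold of energy $1$. Along $K$ the Hessian gives the spectral splitting
\begin{equation}\label{eq:split}
T_c\Lambda M=N_c\oplus T_cK\oplus N_c^+
\end{equation}
into its negative space, kernel and positive space. The reversal $\theta(c)(t)=c(-t)$ is an isometry of $\Lambda M$ that preserves $E$ and this splitting. On $K\cong T^1M$ it acts by $v\mapsto-v$.

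Write $DN$ and $SN$ for the disc and sphere bundles of $N$. Exponentiating a small multiple of $DN$ gives a $\theta$-equivariant map $DN\to\Lambda M$ that sends $SN$ into $\{E<1\}$. There are no critical values in $(0,1)$. Hence the negative gradient flow carries the image of $SN$ to short loops, which we contract to their base points along minimal geodesics. Both deformations commute with $\theta$. Attaching them as a collar gives an equivariant map
\begin{equation}\label{eq:f}
f:(DN,SN)\longrightarrow(\Lambda M,M).
\end{equation}

Identify $\IR/\IZ$ with $\IS^1=\partial D^2\subset\IC$. The evaluation $(c,t)\mapsto c(t)$ extends to $\Lambda M\times\IS^1\cup M\times D^2$ by $(p,z)\mapsto p$. Taking the product with $[D^2,\IS^1]$, then the boundary, and then the evaluation defines a homomorphism
\[
\operatorname{sw}:H_i(\Lambda M,M)\longrightarrow H_{i+1}(M).
\]
It sends a disc of loops to the sphere which these loops sweep out.

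\begin{lemma}\label{lem:sweep}
The bundle $N$ has rank $a-1$. The restriction of $f$ to a fiber sweeps out a sphere on which $y$ is nonzero.
\end{lemma}

\begin{proof}
Let $\iota$ be the rank. Along a closed geodesic, every periodic normal field is the sum of a periodic Jacobi field and a field vanishing at the base point. So the index equals the number of interior conjugate points, counted with multiplicity. The critical manifolds of energy greater than $1$ therefore have index at least $\iota+d-1\geq\iota+2$. By Morse--Bott theory, $H_i(\Lambda M,M)$ vanishes for $i<\iota$. For $i=\iota$ it is $\IZ/2\IZ$, generated by a fiber of \eqref{eq:f}.

The inclusion $M\subset\Lambda M$ is a section of a fibration with $(a-2)$-connected fiber $\Omega M$. Hence $\iota\geq a-1$. By the Hurewicz theorem, the generator of $H_a(M)$ is represented by a sphere, and this sphere is swept out by an $(a-1)$-disc of circles. So $\operatorname{sw}$ is nonzero on $H_{a-1}(\Lambda M,M)$. Both assertions follow.
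\end{proof}

\subsection{Nearby metrics}\label{sec:nearby}

We write $|\cdot|_m$ for the $C^m$-norm and $\|\cdot\|_s$ for the Sobolev $H^s$-norm. For a metric $\tilde g$ near $g$ and $v\in T^1M$, let $\tilde\gamma_v$ be the $\tilde g$-geodesic of unit $\tilde g$-speed with initial direction $v$.

Let $\Psi$ be a smooth function on a fixed compact set that depends on $\tilde g$. We call it \emph{tame} if there is $r$ such that, on a $C^r$-neighborhood of $g$ and for all $m$,
\[
|\Psi|_m\leq C_m|\tilde g|_{m+r}
\]
and $\tilde g\mapsto\Psi$ is continuous from $C^{m+r}$ to $C^m$. Tameness is preserved by derivatives, products, compositions and inversion of diffeomorphisms \cite[Part II, Section 2]{Ha}. The geodesic flow on a bounded time interval is tame. This follows by differentiating the geodesic equation and using interpolation and Gronwall's inequality.

Fix a finite atlas and a small $\varepsilon>0$ such that every ball of radius $3\varepsilon$ lies in a fixed compact part of a chart. For $v\in T^1_xM$ we have in this chart $\tilde\gamma_v(t)=x+t\,\mu(v,t)$, with $\mu$ smooth and $\mu(v,0)$ a positive multiple of $v$. We take $\varepsilon$ so small that, for $\tilde g$ near $g$, the map
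\begin{equation}\label{eq:polar}
(v,t)\longmapsto(\omega,\rho)=(\mu/|\mu|,\ t|\mu|)
\end{equation}
embeds $T^1_xM\times[-\varepsilon,\varepsilon]$ into $\IS^{d-1}\times\IR$.

Choose $\psi_0\in C_c^\infty((-\varepsilon,\varepsilon))$ equal to $1$ near $0$. Define $\psi_1\in C^\infty_c((0,1))$ by $\psi_1(t)=1-\psi_0(t)-\psi_0(t-1)$ for $0<t<1$, and set
\[
I_{\tilde g}h(v)=\int_\IR(\psi_0+\psi_1)(t)\;
h\bigl(\dot{\tilde\gamma}_v(t),\dot{\tilde\gamma}_v(t)\bigr)\,dt .
\]
If $\tilde g$ is Zoll, this is the integral over one period. For $v\in T^1_xM$ we also set
\[
\mathcal D(\tilde g)(v)=\tilde g\bigl(\exp_x^{-1}\tilde\gamma_v(1),\ \dot{\tilde\gamma}_v(0)\bigr),
\]
where $\exp$ is the exponential map of $g$. The function $\mathcal D(\tilde g)$ is tame, and it vanishes if $\tilde g$ is Zoll.

\begin{lemma}\label{lem:taylor}
Let $\tilde g$ be Zoll, and let $\tilde g$ and $\tilde g+h$ be sufficiently $C^4$-close to $g$. Then
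\[
|2\mathcal D(\tilde g+h)+I_{\tilde g}h|_1+|I_{\tilde g+h}h-I_{\tilde g}h|_1\leq C|h|_3^2,
\]
where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
Consider the metrics $\tilde g+\tau h$. Let $W$ be the variation field of $\tilde\gamma_v$ at $\tau=0$. Then $W(0)=0$, and differentiating the unit speed condition gives
\[
\frac d{dt}\,\tilde g(W,\dot{\tilde\gamma}_v)=-\tfrac12h(\dot{\tilde\gamma}_v,\dot{\tilde\gamma}_v).
\]
Since $\tilde\gamma_v$ is $1$-periodic, the derivative of $\mathcal D(\tilde g+\tau h)$ at $\tau=0$ is $-\frac12I_{\tilde g}h$.

The geodesic vector field contains one derivative of the metric. By Gronwall's inequality, the first and second $\tau$-derivatives of its flow are bounded in $C^1$ by $C|h|_3$ and $C|h|_3^2$, respectively. Taylor's formula gives both estimates.
\end{proof}

\section{Finding Jacobi fields without interior zeros}

Fix $x\in M$. The reversal acts freely on $T^1_xM$, so $N|_{T^1_xM}$ descends to a bundle $\bar N$ of rank $a-1$ over $P(T_xM)\cong\IR P^{d-1}$. Let $\eta$ be the tautological line bundle and $u=w_1(\eta)$.

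\subsection{The top Stiefel--Whitney class of the negative bundle}

\begin{prop}\label{prop:sw}
We have $w_{a-1}(\bar N)=u^{a-1}$.
\end{prop}

\begin{proof}
The sphere bundle of $N\oplus\IC$ is $DN\times\IS^1\cup SN\times D^2$. Composing \eqref{eq:f} with the evaluation maps it to $M$. Since $f$ is equivariant, this map is invariant under $(\nu,z)\mapsto(\theta\nu,\bar z)$. Restricting to $T^1_xM$ and dividing by the involution, we obtain
\[
\Phi:SV\longrightarrow M,\qquad V=\bar N\oplus\IR\oplus\eta .
\]
By Lemma~\ref{lem:sweep}, the class $\Phi^*y$ is nonzero on each fiber $\IS^a$. Its coboundary $U\in H^{a+1}(DV,SV)$ is therefore the Thom class.

For $0<i<a$ we have $H^{a+i}(M)=0$, and so $Sq^iy=0$. Steenrod squares commute with pullbacks and coboundaries. Thom's formula $Sq^iU=w_i(V)\,U$ \cite[\S8]{MS} thus gives $w_i(V)=0$. Since $w(V)=w(\bar N)(1+u)$, this means $w_i(\bar N)=u\,w_{i-1}(\bar N)$ for $0<i<a$.
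\end{proof}

\subsection{Broken Jacobi fields}

\begin{prop}\label{prop:jacobi}
For every nonzero $\xi\in T_xM$ there is a unit vector $v\perp\xi$ such that the Jacobi field $Y_v$ along $\gamma_v$ with $Y_v(0)=0$ and $Y_v'(0)=\xi$ has no zero in $(0,1)$.
\end{prop}

\begin{proof}
Put
\[
C=\{(v,\tau):\ v\in T^1_xM,\ v\perp\xi,\ 0<\tau<1,\ Y_v(\tau)=0\}.
\]
As $Y_v'(0)=Y_v'(1)=\xi$, these zeros stay uniformly away from $0$ and $1$. So $C$ is compact. For each $v$ there are only finitely many $\tau$. For $(v,\tau)\in C$ define
\[
Z_{v,\tau}(t)=
\begin{cases}
\phantom{-}Y_v(t),&0\leq t\leq\tau,\\
-Y_v(t),&\tau\leq t\leq1.
\end{cases}
\]
This is an element of $T_{\gamma_v}\Lambda M$ that depends continuously on $(v,\tau)$. Let $Z^-_{v,\tau}$ be its $N$-component in \eqref{eq:split}. From $Y_{-v}(t)=-Y_v(1-t)$ we get
\begin{equation}\label{eq:equiv}
\theta Z^-_{v,\tau}=Z^-_{-v,\,1-\tau}.
\end{equation}

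We claim that, for fixed $v$, the convex hull of the vectors $Z^-_{v,\tau}$ does not contain $0$. A convex combination of the $Z_{v,\tau}$ has the form $Z=\sigma Y_v$. Here $\sigma$ is a step function that jumps only at zeros of $Y_v$, equals $1$ near $t=0$, and equals $-1$ near $t=1$. Integration by parts between consecutive zeros shows that the Hessian of $E$ vanishes on $(Z,Z)$. If the $N$-component of $Z$ were zero, then $Z$ would lie in the kernel of the Hessian and would be smooth. But its one-sided derivatives at $0\in\IR/\IZ$ are $\xi$ and $-\xi$. This proves the claim.

By \eqref{eq:equiv}, the vectors $Z^-_{v,\tau}$ define a compact subset $\bar C$ of $\bar N|_{P(\xi^\perp)}$. By the claim, each fiber contains a vector whose inner product with all elements of $\bar C$ in that fiber is positive. Extend this vector to a local section. Since $\bar C$ is compact, the section has the same property in all nearby fibers. The property is convex, so a partition of unity gives a section over $P(\xi^\perp)$ that has it everywhere.

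If the proposition were false, $\bar C$ would meet every fiber, and this section would have no zero. Then $w_{a-1}(\bar N)$ would vanish on $P(\xi^\perp)\cong\IR P^{d-2}$. By Proposition~\ref{prop:sw} and \eqref{eq:dim}, it does not.
\end{proof}

\begin{remark}
For a sphere we have $a=d$, and $u^{a-1}$ restricts to zero on $\IR P^{d-2}$. On the round sphere every $Y_v$ does vanish at $t=\frac12$.
\end{remark}

\section{Inverting the X-ray transform}

We identify vectors and covectors by $g$. Fix $\xi_0\in T^*_{x_0}M\setminus\{0\}$, and choose $v_0\perp\xi_0$ by Proposition~\ref{prop:jacobi}. We work in a chart around $x_0$ as in Section~\ref{sec:nearby}. Let $\chi\geq0$ be a smooth function on $T^1M$, supported near $v_0$, with $\chi(v_0)>0$. For a function $\varphi$ on $T^1M$ put
\[
(\chi_*\varphi)(x)=\int_{T^1_xM}\chi(v)\,\varphi(v)\;v\otimes v\,dv .
\]
The cutoffs $\psi_0$ and $\psi_1$ give a decomposition
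\[
\chi_*I_{\tilde g}=T_{\tilde g}+F_{\tilde g}
\]
into a short time part and a long time part.

\subsection{The long time part}

\begin{lemma}\label{lem:far}
If the support of $\chi$ is small enough, there are a closed conic neighborhood $\Gamma\subset\IR^d$ of $\xi_0$ and an integer $r$ with the following property. For $\tilde g$ sufficiently $C^r$-close to $g$, the Fourier transform of $F_{\tilde g}h$ is
\[
\widehat{F_{\tilde g}h}(\xi)=\int_M\kappa_{\tilde g}(\xi,p)\,h(p)\,dp ,
\]
where $\kappa_{\tilde g}(\xi,p)$ is continuous in $(\tilde g,\xi,p)$ and
\[
|\kappa_{\tilde g}(\xi,p)|\leq C_m\,|\tilde g|_{m+r}\,(1+|\xi|)^{-m}
\qquad\text{for all }\xi\in\Gamma,\ m\geq0 .
\]
\end{lemma}

\begin{proof}
The Fourier transform is an integral over $(v,t)\in T^1M\times(0,1)$. Replace $v$ by the direction $w\in T^1M$ of $\dot{\tilde\gamma}_v(t)$. This gives the stated formula with
\[
\kappa_{\tilde g}(\xi,p)=\int_0^1\int_{T^1_pM}e^{-i\xi\cdot\tilde\gamma_w(-t)}\,b(w,t)\,dw\,dt .
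\]
The amplitude $b$ is tame. It vanishes unless $v\in\operatorname{supp}\chi$ and $t\in\operatorname{supp}\psi_1$.

We show that the phase is not stationary in $w$. First let $\tilde g=g$, $\xi=\xi_0$ and $w=\dot\gamma_{v_0}(t)$, and write $Y=Y_{v_0}$. Vary $w$ inside $T^1_pM$ in the direction $Y(t)$. This produces the Jacobi field $J$ along $\gamma_{v_0}$ with $J(t)=0$ and $J'(t)=Y(t)$. The derivative of $\xi_0\cdot\gamma_w(-t)$ is $\langle\xi_0,J(0)\rangle$. Since the Wronskian is constant,
\[
\langle\xi_0,J(0)\rangle=-|Y(t)|^2 .
\]
By the choice of $v_0$, this is bounded away from zero on $\operatorname{supp}\psi_1$.

By compactness, the $w$-gradient of the phase has length at least $c|\xi|$ on the support of $b$, provided that $\operatorname{supp}\chi$, $\Gamma$ and $|\tilde g-g|_r$ are small. We integrate by parts $m$ times in $w$ and estimate the resulting products of tame functions by interpolation.
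\end{proof}

\subsection{The short time part}

In the variables \eqref{eq:polar}, the operator $T_{\tilde g}$ takes the form
\[
T^Bh(x)=\int_{\IS^{d-1}}\int_\IR B(x,\omega,\rho)\,h(x+\rho\omega)\,d\rho\,d\omega .
\]
The matrix valued function $B$ is tame and is supported in a fixed compact set. By \cite[Appendix B]{DPSU}, for every smooth compactly supported $B$ the operator $T^B$ is a classical pseudodifferential operator of order $-1$. Its principal symbol is $2\pi\int B(x,\omega,0)\,\delta_0(\omega\cdot\xi)\,d\omega$, where $\delta_0$ is the Dirac measure on $\IR$.

By the closed graph theorem, the full symbol depends continuously on $B$. Hence there is $k_0$ such that, for all $c\in C_c^\infty(\IR^d)$,
\begin{equation}\label{eq:TB}
\|T^Bh\|_1\leq C|B|_{k_0}\|h\|_0,\qquad
\|[c,T^B]h\|_1\leq C_c|B|_{k_0}\|h\|_{-1}.
\end{equation}
Moreover, $[\partial_{x_i},T^B]=T^{\partial_{x_i}B}$. Suppose that $|B|_{k_0+1}$ is bounded. The Leibniz rule and interpolation then give, for $|\alpha|=s\geq1$,
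\begin{equation}\label{eq:comm}
\|T^Bh\|_s+\|[c\,\partial^\alpha,T^B]h\|_1
\leq C_{s,c}\bigl(\|h\|_{s-1}+|B|_{s+k_0}\|h\|_0\bigr).
\end{equation}

The next lemma is the usual symbol computation for tensors, compare \cite{SU1}.

\begin{lemma}\label{lem:symbol}
The principal symbols of $T_g$ and $\delta$ have no common kernel at $(x_0,\xi_0)$.
\end{lemma}

\begin{proof}
The principal symbol $\sigma$ of $T_g$ satisfies
\[
\langle\sigma(x_0,\xi_0)h,h\rangle=2\pi\int_{T^1_{x_0}M}\chi(v)\,|h(v,v)|^2\,\delta_0(\langle\xi_0,v\rangle)\,dv .
\]
If this vanishes, then the quadratic form $h$ vanishes near $v_0$ in $\xi_0^\perp$, and hence on all of $\xi_0^\perp$. If the symbol of $\delta$ also annihilates $h$, then $h(\xi_0,\cdot)=0$. Together these give $h=0$.
\end{proof}

\subsection{A parametrix with tame estimates}

\begin{prop}\label{prop:inverse}
There are an integer $k$, a $C^k$-neighborhood $\mathcal U$ of $g$, and the following linear operators with values in symmetric $2$-tensors:
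\begin{itemize}
\item an operator $Q$ that is bounded from $C^{s+1}(T^1M)$ to $H^s$ for all integers $s\geq0$,
\item a pseudodifferential operator $Q_0$ of order $-1$,
\item an operator $\Pi$ of finite rank with smooth Schwartz kernel.
\end{itemize}
For every $\tilde g\in\mathcal U$, the operator
\[
A_{\tilde g}=QI_{\tilde g}+Q_0\delta+\Pi
\]
is invertible on $L^2$. It converges to $A_g$ in operator norm as $|\tilde g-g|_k\to0$. For all even $s\geq0$,
\begin{equation}\label{eq:tame}
\|A_{\tilde g}^{-1}\varphi\|_s\leq C_s\bigl(\|\varphi\|_s+|\tilde g|_{s+k}\|\varphi\|_0\bigr).
\end{equation}
\end{prop}

\begin{proof}
The conclusion of Lemma~\ref{lem:symbol} persists on a conic neighborhood of $(x_0,\xi_0)$. We choose this neighborhood so that its covectors lie in the cone of Lemma~\ref{lem:far}. Finitely many such sets $W_j$ cover $T^*M\setminus0$. We mark the corresponding objects with the index $j$.

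On $W_j$ there are smooth homogeneous symbols $q_j$ and $p_j$, of degrees $1$ and $-1$, with
\[
q_j\,\sigma(T_{g,j})+p_j\,\sigma(\delta)=\mathrm{id}.
\]
Let $(\beta_j)$ be a homogeneous partition of unity subordinate to $(W_j)$, cut off near $\xi=0$. Put $Q_j=(\beta_jq_j)(x,D)$ in the $j$-th chart. Let $Q_0$ have principal symbol $\sum_j\beta_jp_j$, and let $Q=\sum_jQ_j\chi_{j*}$. Then
\[
QI_{\tilde g}+Q_0\delta=L_{\tilde g}+R_{\tilde g},\qquad
L_{\tilde g}=\sum_jQ_jT_{\tilde g,j}+Q_0\delta,\qquad
R_{\tilde g}=\sum_jQ_jF_{\tilde g,j}.
\]
The operator $Q_j$ only uses frequencies in $\Gamma_j$. For large $k$, Lemma~\ref{lem:far} with $m=s+d+1$ therefore gives
\begin{equation}\label{eq:R}
\|R_{\tilde g}h\|_s\leq C_s|\tilde g|_{s+k}\|h\|_0 .
\end{equation}
As $|\tilde g-g|_k\to0$, the same lemma and dominated convergence give $R_{\tilde g}\to R_g$ in the operator norm on $L^2$. By \eqref{eq:TB} we also have $L_{\tilde g}\to L_g$.

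The operator $L_g$ is pseudodifferential of order $0$, and its principal symbol is the identity. So $L_g+R_g$ is the identity plus a compact operator, and it is Fredholm of index zero. Smooth tensors are dense in $L^2$, so it becomes invertible after adding a suitable $\Pi$. If $\mathcal U$ is small, then for all $\tilde g\in\mathcal U$ the operators $A_{\tilde g}$ have uniformly bounded inverses, $L_{\tilde g}$ is elliptic, and
\begin{equation}\label{eq:elliptic}
\|h\|_0\leq C\bigl(\|L_{\tilde g}h\|_0+\|h\|_{-1}\bigr).
\end{equation}

It remains to prove \eqref{eq:tame} for even $s\geq2$. Let $\varphi\in H^s$ and $h=A_{\tilde g}^{-1}\varphi$. By \eqref{eq:R} and ellipticity, $h\in H^s$. In a chart, the operator $D=(1+\nabla^*\nabla)^{s/2}$ is $\sum_{|\alpha|=s}c_\alpha\partial^\alpha$ plus terms of lower order, with scalar $c_\alpha$. We have
\[
[c_\alpha\partial^\alpha,Q_jT^B]=[c_\alpha\partial^\alpha,Q_j]\,T^B+Q_j\,[c_\alpha\partial^\alpha,T^B],
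\]
and $[c_\alpha\partial^\alpha,Q_j]$ has order $s$. Both terms are controlled by \eqref{eq:comm}. The lower order terms of $D$ are controlled by \eqref{eq:TB} and \eqref{eq:comm}, and $[D,Q_0\delta]$ is a fixed operator of order $s-1$. Hence
\[
\|[D,L_{\tilde g}]h\|_0\leq C_s\bigl(\|h\|_{s-1}+|\tilde g|_{s+k}\|h\|_0\bigr).
\]
Apply \eqref{eq:elliptic} to $Dh$, and use $L_{\tilde g}h=\varphi-R_{\tilde g}h-\Pi h$. We obtain
\[
\|h\|_s\leq C_s\bigl(\|\varphi\|_s+\|h\|_{s-1}+|\tilde g|_{s+k}\|h\|_0\bigr).
\]
Interpolation absorbs $\|h\|_{s-1}$, and $\|h\|_0\leq C\|\varphi\|_0$. This proves \eqref{eq:tame}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $h\in\mathcal K_g$, then $h=A_g^{-1}\Pi h$. The image of $A_g^{-1}\Pi$ is finite dimensional. It consists of smooth tensors by \eqref{eq:tame}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thmA}]
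We enlarge $k$ so that $k\geq d+9$ and
\[
|\mathcal D(\tilde g)|_{s+1}\leq C_s|\tilde g|_{s+k}
\]
for all $s\geq0$ and all $\tilde g$ that are $C^k$-close to $g$. For $\epsilon>0$ let
\[
\mathcal Z_\epsilon=\{h\in C^\infty:\ \delta h=0,\ |h|_k\leq\epsilon,\ g+h\text{ is Zoll}\}.
\]
Let $P$ be the $L^2$-orthogonal projection onto $\mathcal K_g$. We prove three claims.

\medskip
\noindent\textbf{Claim 1.} For small $\epsilon$, the set $\mathcal Z_\epsilon$ is compact in the $C^\infty$-topology.

\medskip
Let $S_\lambda$, $\lambda\geq1$, be the usual smoothing operators. They satisfy
\[
|S_\lambda h|_j\leq C_j\lambda^j|h|_0\quad(j\geq0),\qquad
|h-S_\lambda h|_j\leq C_m\lambda^{j-m}|h|_m\quad(j\leq m).
\]
For $h\in\mathcal Z_\epsilon$ put
\[
g^\lambda=g+S_\lambda h,\qquad h^\lambda=h-S_\lambda h .
\]
Then $|g^\lambda-g|_k\leq C\epsilon$. We fix $\epsilon$ so small that Lemma~\ref{lem:taylor} and Proposition~\ref{prop:inverse} apply to all these metrics.

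Suppose that $\mathcal Z_\epsilon$ is bounded in $C^m$ for some $m\geq k$, as it is for $m=k$. We show that it is bounded in $C^{m+1}$. The constants below do not depend on $h$ or $\lambda$. Lemma~\ref{lem:taylor}, applied to the Zoll metric $g+h$ and the increment $-h^\lambda$, gives
\[
I_{g^\lambda}h^\lambda=2\mathcal D(g^\lambda)+e_\lambda,\qquad
|e_\lambda|_1\leq C|h^\lambda|_3^2\leq C\lambda^{6-2m}.
\]
Since $\delta h=0$, it follows that
\[
A_{g^\lambda}h^\lambda=\varphi_\lambda+Qe_\lambda,\qquad
\varphi_\lambda=2Q\mathcal D(g^\lambda)-Q_0\delta S_\lambda h+\Pi h^\lambda .
\]
Here $\|\varphi_\lambda\|_0\leq C$ and $\|\varphi_\lambda\|_s\leq C_s\lambda^{s+k}$. Put $u_\lambda=S_\lambda h+A_{g^\lambda}^{-1}\varphi_\lambda$, so that $h-u_\lambda=A_{g^\lambda}^{-1}Qe_\lambda$. By \eqref{eq:tame}, for every even $s$,
\[
\|h-u_\lambda\|_0\leq C\lambda^{6-2m},\qquad \|u_\lambda\|_s\leq C_s\lambda^{s+k}.
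\]
Let $r=2m-7$ and $s>r$. Interpolation gives
\[
\|u_{2\lambda}-u_\lambda\|_r\leq C_s\,\lambda^{(6-2m)(1-r/s)+(s+k)r/s}.
\]
The exponent tends to $-1$ as $s\to\infty$. Fix $s$ for which it is negative, and sum over $\lambda=1,2,4,\dots$. This yields $\|h\|_{2m-7}\leq C$. As $m\geq d+9$, the Sobolev embedding theorem gives $|h|_{m+1}\leq C$. By induction, $\mathcal Z_\epsilon$ is bounded in every $C^m$.

It remains to see that $\mathcal Z_\epsilon$ is closed. All geodesics of a limit metric are $1$-periodic. A geodesic of least period $1/j$ with $j\geq2$ would also have a period in $[\frac13,\frac12]$. The metric $g$ has no such geodesic, and by compactness neither does any metric $C^2$-close to $g$. So the limit is Zoll. The Arzel\`a--Ascoli theorem now proves Claim~1.

\medskip
\noindent\textbf{Claim 2.} For small $\epsilon$, all $h,h'\in\mathcal Z_\epsilon$ satisfy
\[
\|h'-h\|_0\leq2\,\|P(h'-h)\|_0 .
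\]

Otherwise there are $h_i\neq h_i'$ in $\mathcal Z_{1/i}$ such that
\[
u_i=\frac{h_i'-h_i}{\|h_i'-h_i\|_0}
\qquad\text{satisfies}\qquad\|Pu_i\|_0<\tfrac12 .
\]
By Claim~1, both sequences $h_i$ and $h_i'$ tend to $0$ in $C^\infty$. Fix an integer $s>3+d/2$. Both $g+h_i$ and $g+h_i'$ are Zoll, so Lemma~\ref{lem:taylor}, the Sobolev embedding theorem and interpolation give
\[
|I_{g+h_i}(h_i'-h_i)|_1\leq C\|h_i'-h_i\|_s^2\leq C\|h_i'-h_i\|_0\,\|h_i'-h_i\|_{2s}.
\]
Thus $|I_{g+h_i}u_i|_1\to0$. Since $\delta u_i=0$, we have
\[
u_i=A_{g+h_i}^{-1}\bigl(QI_{g+h_i}u_i+\Pi u_i\bigr).
\]
The operator $\Pi$ has finite rank and $A_{g+h_i}^{-1}\to A_g^{-1}$. Hence a subsequence of $u_i$ converges in $L^2$ to a tensor $u$ with $\|u\|_0=1$ and $\delta u=0$.

The operators $I_{g+h_i}$ are uniformly bounded from $L^2$ to $L^2(T^1M)$, and they converge to $I_g$ on smooth tensors. So $I_gu=0$. Therefore $u\in\mathcal K_g$ and $\|Pu\|_0=1$, a contradiction.

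\medskip
\noindent\textbf{Claim 3.} Let $\epsilon>0$. Every Zoll metric $\tilde g$ that is sufficiently $C^{k+3}$-close to $g$ is isometric to $g+h$ for some $h\in\mathcal Z_\epsilon$.

\medskip
This is the gauge fixing behind Ebin's slice theorem \cite{Eb}. Fix $0<\alpha<1$ and consider
\[
(X,\tilde g)\longmapsto\delta\bigl((\exp X)^*\tilde g\bigr).
\]
Here $\tilde g$ varies in $C^{k+3}$, and $X$ is a vector field of class $C^{k+1,\alpha}$ that is $L^2$-orthogonal to the Killing fields of $g$. The map is continuously differentiable near $(0,g)$. Its values are $1$-forms of class $C^{k-1,\alpha}$, which are orthogonal to the Killing fields because they are divergences.

The derivative in $X$ at $(0,g)$ is $X\mapsto\delta\mathcal L_Xg$. This operator is elliptic and self-adjoint, and its kernel consists of the Killing fields. It is therefore an isomorphism between the spaces just described. The implicit function theorem gives a small $X$ with $\delta((\exp X)^*\tilde g)=0$. Since $\tilde g$ is smooth, this is a quasilinear elliptic system with smooth coefficients, and so $X$ is smooth. Then $h=(\exp X)^*\tilde g-g$ lies in $\mathcal Z_\epsilon$.

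\medskip
Now fix $\epsilon$ as in Claims~1 and~2, and put $Z=P(\mathcal Z_\epsilon)$. The map $P:\mathcal Z_\epsilon\to Z$ is a continuous bijection defined on a compact space, and hence a homeomorphism. Set
\[
g_z=g+(P|_{\mathcal Z_\epsilon})^{-1}(z).
\]
This family is continuous in the $C^\infty$-topology, and Claim~2 gives
\[
\|z-z'\|_0\leq\|g_z-g_{z'}\|_0\leq2\|z-z'\|_0 .
\]
This proves (i). Claim~3 proves (ii) with $\ell=k+3$. Finally, the classes of the $g_z$ form a compact neighborhood of the class of $g$ in the space of isometry classes of Zoll metrics, equipped with the quotient of the $C^\infty$-topology.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} L.~Ambrozio and D.~Guajardo, \emph{Equivariant constructions of spheres with Zoll families of minimal spheres}, arXiv:2501.16032.

\bibitem{Be} A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

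\bibitem{DPSU} N.~Dairbekov, G.~Paternain, P.~Stefanov and G.~Uhlmann, \emph{The boundary rigidity problem in the presence of a magnetic field}, Adv. Math. \textbf{216} (2007).

\bibitem{Di} J.~Dittmer, \emph{The Berger conjecture for three dimensional manifolds}, arXiv:2610.41006.

\bibitem{Eb} D.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15} (1970).

\bibitem{GG} D.~Gromoll and K.~Grove, \emph{On metrics on $S^2$ all of whose geodesics are closed}, Invent. Math. \textbf{65} (1981).

\bibitem{Gu} V.~Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. \textbf{22} (1976).

\bibitem{Ha} R.~Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982).

\bibitem{Ki} K.~Kiyohara, \emph{Riemannian metrics with periodic geodesic flows on projective spaces}, Japan. J. Math. \textbf{13} (1987).

\bibitem{Kl} W.~Klingenberg, \emph{Lectures on closed geodesics}, Springer, 1978.

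\bibitem{LS} C.~Li and K.~Song, \emph{Zoll manifolds of type $\mathbb{CP}^n$ with entire Grauert tubes}, arXiv:2501.15682.

\bibitem{MS} J.~Milnor and J.~Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

\bibitem{MSU} F.~Monard, P.~Stefanov and G.~Uhlmann, \emph{The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys. \textbf{337} (2015).

\bibitem{OAI} OpenAI, \emph{The metric Blaschke theorem}, preprint, 2026, github.com/openai/math.

\bibitem{RW} M.~Radeschi and B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. \textbf{210} (2017).

\bibitem{SU1} P.~Stefanov and G.~Uhlmann, \emph{Integral geometry of tensor fields on a class of non-simple Riemannian manifolds}, Amer. J. Math. \textbf{130} (2008).

\bibitem{SU2} P.~Stefanov and G.~Uhlmann, \emph{The geodesic X-ray transform with fold caustics}, Anal. PDE \textbf{5} (2012).

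\bibitem{Ts} C.~Tsukamoto, \emph{Infinitesimal Blaschke conjectures on projective spaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 339--356.

\end{thebibliography}

\end{document}
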